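\documentclass[a4paper, 12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{times, amsfonts, amssymb, amsthm, mathtools}
\usepackage[margin=1in]{geometry}

\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Bscr}{\mathcal{B}}
\newcommand{\Kscr}{\mathcal{K}}
\newcommand{\Mscr}{\mathcal{M}}
\newcommand{\Nscr}{\mathcal{N}}
\newcommand{\Xscr}{\mathcal{X}}
\newcommand{\Yscr}{\mathcal{Y}}
\newcommand{\AM}{\mathsf{AM}}
\newcommand{\ip}[1]{\left\langle #1 \right\rangle}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\kb}[2]{|#1\rangle\langle #2|}

\title{Subsampling of Entangled Free Games}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Upper and lower bounds are obtained for the number of sampled questions that determine the value of a free game, when the players may share entanglement of any dimension. For answers of bounded length and error $\epsilon$, this number is shown to be $\exp(\epsilon^{-\Theta(1)})$, whereas it is polynomial in $1/\epsilon$ for classical players. The lower bound holds for every estimator and for one-bit answers. It follows from a reduction that makes the questions of an arbitrary game independent, at a cost only polynomial in their length. As an application, free entangled proof systems with one-bit answers are shown to decide exactly $\mathsf{BPP}$ when the gap is constant, and every recursively enumerable language when the gap is inverse polylogarithmic.
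\end{abstract}

\section{Introduction}

A two-player game is called free if the referee draws the two questions independently. Free games are the bipartite form of dense constraint satisfaction problems, and they define the proof system $\AM(2)$ of Aaronson, Impagliazzo and Moshkovitz \cite{aim}. Much of their theory rests on subsampling: the optimal winning probability is determined to within $\epsilon$ by a random set of questions, whose size is polynomial in $1/\epsilon$ and the answer length \cite{afkk, bhhs, aim}. This is the reason that $\AM(2)=\AM$.

In these results a strategy is a labeling of the questions by answers. If the players share entanglement, each question is instead assigned a measurement, on a space whose dimension is not bounded. Entangled games can verify every recursively enumerable language \cite{mipre}, and this remains true with answers of constant length \cite{dong}. It also remains true for free games, provided that the answers have polylogarithmic length \cite{nz}. Two questions are left open by this work, and to our knowledge neither has been answered. Does subsampling survive entanglement, and at what cost? And what can a free entangled game verify when its answers are short?

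We answer both questions for answers of bounded length. Subsampling survives, but its cost becomes exponential. The verifying power of the game falls from $\mathsf{RE}$ to $\mathsf{BPP}$ as the gap grows, and the first loss of power occurs at a gap of $(\log n)^{-\Theta(1)}$.

The approach is taken from Choi \cite{choi}, who showed that every co-clustering of a matrix sampled from a graphon extends to the underlying populations. His proof passes to support functions. These are averages of pointwise maxima over labels, so that the labels of the sampled points drop out, and what remains is controlled by a dimension-free estimate in Hilbert space. We apply this idea with the maximum over labels replaced by a maximum over measurements. It gives the upper bound directly. It also identifies the question behind the lower bound, which is how much information one player's fixed measurements can store in the other player's support function. We show that a polynomial number of measurements can store an arbitrary table of exponential size.

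Section \ref{sec: related} reviews earlier work. Section \ref{sec: main} formulates the problem and states the sampling bounds and the reduction. Section \ref{sec: application} applies them to interactive proofs. Section \ref{sec: proofs} outlines and proves the two main theorems, and the application is proven in the Appendix.

\section{Related Works} \label{sec: related}

The papers \cite{afkk, bhhs} prove subsampling theorems for dense constraint satisfaction problems, and \cite{aim} transfers them to classical free games. For fixed alphabets the sample size was recently reduced to $O(\epsilon^{-2})$ in \cite{beiwu}; see also \cite{bk} for Max-Cut and \cite{bernasconi} for large arity. These proofs use the finiteness of the set of labels. Theorem \ref{th: sampling} shows that their polynomial rates are false for the entangled value.

The closest work is that of Natarajan and Zhang \cite{nz}. They obtain $\mathsf{RE}$ from free games with a constant number of questions and answers of polylogarithmic length. They also show that the question and answer lengths cannot both be $o(\log n)$. Their lower bound places no restriction on the answers once the questions are long. Theorem \ref{th: complexity} treats this opposite regime, using their advice argument together with subsampling.

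Two methods for making a game free are in use. Birthday repetition \cite{aim} turns questions of $d$ bits into answers of about $2^{d/2}$ symbols. Introspection \cite{mipre, nz} applies to structured question distributions, and the players must report the questions in their answers. Theorem \ref{th: reduction} applies to any distribution and uses one-bit answers, in exchange for a gap that is inverse polynomial in $d$.

Several ingredients are borrowed. The Hilbert space estimate is Maurey's sampling argument \cite{pisier}, which takes the place of the lemma from \cite{biau} used in \cite{choi}. The reduction uses the history states of Feynman and Kitaev \cite{ksv}, and enforces anticommutation as in self-testing by the CHSH game \cite{mys}. The device for storing a table is a wreath product construction, as in \cite{neumann}; a similar device appears in catalytic branching programs \cite{potechin}.

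\section{Subsampling of entangled free games} \label{sec: main}

\subsection{Problem Formulation}

\paragraph{Games and strategies} The two players are called Alice and Bob.

\begin{definition}[Game]
A game $G$ with $k$ answers consists of finite sets $\Xscr$ and $\Yscr$, a distribution $\mu$ on $\Xscr\times\Yscr$, and a payoff $V:\Xscr\times\Yscr\times\Z_k\times\Z_k\to[0,1]$. It is free if $\mu$ is a product distribution. Its entangled value is
\[
\omega^*(G)=\sup\ \E_{(x,y)\sim\mu}\sum_{a,b}V(x,y,a,b)\ip{\psi,(A_x^a\otimes B_y^b)\psi},
\]
where the supremum is over unit vectors $\psi$ in a tensor product of two finite dimensional spaces, and over measurements (POVMs) $\{A_x^a\}_a$ and $\{B_y^b\}_b$ on the two factors.
\end{definition}

By Naimark dilation, the measurements may be taken to be projective. We omit the tensor sign, regarding the operators of the two players as commuting operators on one space, and write $\ip{X}=\ip{\psi,X\psi}$.

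A game with payoffs in $\{0,1\}$ will be called \emph{perfect} if it is won with certainty by projective measurements on a maximally entangled state. Equivalently, there are projective measurements $\{A_x^a\}$ and $\{B_y^b\}$ on a single finite dimensional space, such that the matrix product $B_y^bA_x^a$ vanishes whenever $\mu(x,y)>0$ and $V(x,y,a,b)=0$.

\paragraph{Sampled game} Given a free game $G$, draw $x_1,\ldots,x_N$ and $y_1,\ldots,y_N$ independently from the two marginals of $\mu$. Let $G_N$ denote the free game whose questions $i,j$ are uniform on $\{1,\ldots,N\}$, with payoff $V(x_i,y_j,a,b)$. An \emph{estimator} is any $[0,1]$-valued function of the sampled questions and of this payoff table.

\subsection{Approximation Result for Subsampling}

Theorem \ref{th: sampling} states that a sample of exponential size is both sufficient and necessary.

\begin{theorem} \label{th: sampling}
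There are absolute constants $C,c,\epsilon_0>0$ such that the following hold for $0<\epsilon\leq\epsilon_0$.
\begin{enumerate}
\item If $G$ is a free game with $k$ answers and $N\geq 2^{Ck^3/\epsilon^2}$, then
\begin{equation} \label{eq: upper}
\E\,|\omega^*(G_N)-\omega^*(G)|\leq\epsilon.
\end{equation}
\item If $N\leq 2^{\epsilon^{-c}}$, then for every estimator $\hat\omega$ there exists a free game $G$ with two answers such that
\begin{equation} \label{eq: lower}
\E\,|\hat\omega-\omega^*(G)|>\epsilon.
\end{equation}
\end{enumerate}
\end{theorem}

The second part is a consequence of the following reduction, in which $G$ need not be free.

\begin{theorem} \label{th: reduction}
There is an absolute integer constant $C_0$ with the following property. Let $G$ be a game with questions in $\{0,1\}^d$, with $k\geq2$ answers, and with payoffs in $\{0,1\}$. Let $\gamma=(dk)^{-C_0}$. Then there exists a free game $G^\circ$ with two answers such that:
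\begin{enumerate}
\item If $G$ is perfect, then $\omega^*(G^\circ)\geq\frac12+4\gamma$.
\item In all cases, $\omega^*(G^\circ)\leq\frac12+\gamma+4\gamma\,\omega^*(G)$.
\item Bob's question is uniform on a set that depends only on $(d,k)$. Alice's question is a function of one draw from $\mu$ and of independent randomness. This function and the payoff of $G^\circ$ do not depend on $\mu$, and both can be computed in time polynomial in $dk$, given access to $V$.
\end{enumerate}
\end{theorem}

\paragraph{Remarks for Theorems \ref{th: sampling} and \ref{th: reduction}}

The sample size in \eqref{eq: upper} does not depend on the number of questions or on the dimension of the shared state. The proof also gives the analog of the extension property in \cite{choi}. Any strategy for Alice's sampled questions extends to her whole population of questions with nearly the same payoff, without changing the state or Bob's measurements.

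The upper bound is the easier half, and a bound of the same shape should also be obtainable from weak regularity and Grothendieck's inequality. The main content of Theorem \ref{th: sampling} is that this shape cannot be improved. We do not determine the best exponent of $1/\epsilon$, which lies between $c$ and $2$, nor the best dependence on $k$.

Theorem \ref{th: reduction} has no analog for classical values. If it did, the proof of \eqref{eq: lower} would contradict the classical subsampling theorems.

\section{Application of Theorems \ref{th: sampling} and \ref{th: reduction} to Interactive Proofs} \label{sec: application}

We consider polynomial time verifiers that associate a free game $G_z$ and a rational threshold $c_z$ with each input $z\in\{0,1\}^n$. The verifier generates the two questions from independent random strings. As in \cite{aim}, it accepts with probability given by the payoff.

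\begin{definition}
A language $L$ belongs to $\AM^*[k,\epsilon]$ if there is such a verifier whose games have $k(n)$ answers, with $\omega^*(G_z)\geq c_z+\epsilon(n)$ for $z\in L$, and $\omega^*(G_z)\leq c_z$ for $z\notin L$.
\end{definition}

\begin{theorem} \label{th: complexity}
\leavevmode
\begin{enumerate}
\item If $k\geq2$ and $\epsilon\in(0,1)$ are constants, then $\AM^*[k,\epsilon]=\mathsf{BPP}$.
\item If $k(n)^3/\epsilon(n)^2=o(\log n)$, then $\AM^*[k,\epsilon]$ does not contain $\mathsf{RE}$.
\item Each language in $\mathsf{RE}$ belongs to $\AM^*[2,(\log n)^{-C}]$ for some constant $C$.
\end{enumerate}
\end{theorem}

\paragraph{Remarks for Theorem \ref{th: complexity}}

Part 1 shows that the two known simplifications of $\mathsf{MIP}^*=\mathsf{RE}$, to constant answer length \cite{dong} and to independent questions \cite{nz}, cannot be had together at constant gap. Parts 2 and 3 show that they can be had together at gap $(\log n)^{-C}$, and that this is optimal up to the value of $C$.

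At constant gap, part 2 implies that free games for $\mathsf{RE}$ need answers of $\Omega(\log\log n)$ bits, however long the questions are. We leave open where the truth lies between this bound and the polylogarithmic length achieved in \cite{nz}.

Part 3 relies on a theorem of \cite{fmz}, which is stated in the Appendix. No other result of this paper depends on it.

\section{Proof of Theorems \ref{th: sampling} and \ref{th: reduction}} \label{sec: proofs}

We first outline the argument and define $G^\circ$. The supporting lemmas are then stated, used to prove the theorems, and finally proven.

\subsection{Proof Sketch}

Let $G$ be free, and let $\Bscr$ denote a choice of the state $\psi$ and of Bob's measurements. For each question $x$, define
\[
H_a(x)=\E_y\sum_bV(x,y,a,b)B_y^b, \qquad \Gamma_\Bscr(x)=\max_{\{A^a\}}\sum_a\ip{A^aH_a(x)}.
\]
Thus $\Gamma_\Bscr(x)$ is the support function of Alice's set of measurements, evaluated in the direction determined by $\Bscr$ and $x$. Since she may choose her measurement separately for each question,
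\begin{equation} \label{eq: support}
\omega^*(G)=\sup_\Bscr\ \E_x\Gamma_\Bscr(x).
\end{equation}
There are three steps.
\begin{itemize}
\item[S1:] Lemma \ref{le: support} shows that the empirical averages of $\Gamma_\Bscr$ converge uniformly over $\Bscr$. This gives \eqref{eq: upper}.
\item[S2:] In $G^\circ$, Alice receives \emph{both} questions $(u,w)$ of $G$. Bob is asked about a single step of a path of length $O(d)$. The bits of $u$ and $w$ select unitaries along the two halves of the path, whose products implement the two measurements of a strategy for $G$. Alice is rewarded for steering Bob to a history state of the path that ends in winning answers. Lemma \ref{le: honest} shows that she can do so if $G$ is perfect.
\item[S3:] Further tests impose linear relations on Bob's projections. Lemmas \ref{le: words}--\ref{le: extract} use them to convert any strategy for $G^\circ$ into a strategy for $G$.
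\end{itemize}

\paragraph{Bob's questions} Let $h=2d+1$ and $m=2h+1$. The path has $m$ positions $s\in\{-h,\ldots,h\}$. For a position $t\neq0$, let $t'$ denote its neighbor nearer to $0$. A pair $(u,w)$ of questions of $G$ determines bits $\beta_t$ by
\[
(\beta_{-1},\ldots,\beta_{-h})=(u_1,\ldots,u_d,0,u_1,\ldots,u_d), \qquad (\beta_1,\ldots,\beta_h)=(w_1,\ldots,w_d,0,w_1,\ldots,w_d).
\]
We write $\Pi_y$ for the projection with which Bob answers $1$ to question $y$, and we name each question after its projection. The basic questions are
\[
P_s\ \ (|s|\leq h), \qquad F_{s,j}\ \ (s\in\{-h,0,h\},\ j\in\Z_k), \qquad D_{t,\beta}\ \ (1\leq|t|\leq h,\ \beta\in\{0,1\}).
\]
For each $(t,\beta)$, abbreviate $D=D_{t,\beta}$, $Q=P_{t'}+P_t$, $Z=P_{t'}-P_t$ and $S=Q-2D$. Consider the linear forms
\begin{equation} \label{eq: forms}
P_s+P_{s'}\ \ (s\neq s'), \qquad F_{s,j}+F_{s,j'}\ \ (j\neq j'), \qquad Q-D, \qquad \tfrac12\left(Q+\tfrac35Z+\tfrac45S\right).
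\end{equation}
For each form $f$ in \eqref{eq: forms}, Bob has one further question $\Pi_f$. Let $\Yscr$ denote the set of all his questions. The \emph{relations} are the linear forms
\begin{equation} \label{eq: relations}
\Pi_f-f\ \ \ (f\text{ in }\eqref{eq: forms}), \qquad\qquad P_s-\sum_jF_{s,j}\ \ \ (s\in\{-h,0,h\}).
\end{equation}
We write a relation as $\ell=\sum_y\ell_y\Pi_y$.

\paragraph{Alice's questions} Alice has a \emph{calibration} question for each $y\in\Yscr$, to which she answers $1$ with a projection $\tilde\Pi_y$. Let $\tilde\ell=\sum_y\ell_y\tilde\Pi_y$ and $\sigma=1+\sum_\ell\sum_y\ell_y^2$, and define
\[
\Delta=\sigma\sum_y\ip{(\Pi_y-\tilde\Pi_y)^2}+2\sum_\ell\ip{\tilde\ell\,\ell}.
\]
She also has \emph{main} questions $x=(u,w,\rho,\alpha)$ with $\rho,\alpha\in\Z_k$, to which she answers $1$ with a projection $E_x$. The forbidden set $\Nscr(x)\subset\Yscr$ consists of the questions
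\begin{gather*}
D_{t,\beta_t}\ \ (t\neq0), \qquad F_{0,j}\ \ (j\neq\rho), \qquad F_{-h,j}\ \ (j\neq\rho+\alpha), \\
F_{h,\rho+\alpha'}\ \ (\alpha'\text{ such that }V(u,w,\alpha,\alpha')=0).
\end{gather*}
The reward $r_x$ and the violation $\nu_x\geq0$ are given by
\[
r_x=\ip{E_xP_0}, \qquad \nu_x^2=\sum_{y\in\Nscr(x)}\ip{E_x\Pi_y}.
\]

\paragraph{Payoff} For a penalty $\lambda>0$ to be chosen, let
\begin{equation} \label{eq: Phi}
\Phi=\E_{(u,w)\sim\mu}\sum_{\rho,\alpha}\left(m^2r_x-\lambda\nu_x^2\right)-\lambda\Delta.
\end{equation}
In $G^\circ$, Bob's question $y$ is uniform on $\Yscr$. With probability $1/2$, Alice receives a uniform calibration question $y'$. Otherwise she receives a main question $x$, with $(u,w)\sim\mu$ and $\rho,\alpha$ uniform. For answers $a,b\in\{0,1\}$, let
\begin{align*}
\varphi(x,y,a,b)&=2k^2|\Yscr|\,ab\,\big(m^2\,1\{y=P_0\}-\lambda\,1\{y\in\Nscr(x)\}\big), \\
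\varphi(y',y,a,b)&=-2\lambda|\Yscr|^2\Big(\sigma(a-b)^2\,1\{y=y'\}+2ab\sum_\ell\ell_{y'}\ell_y\Big).
\end{align*}
The expectation of $\varphi$ under any projective strategy is $\Phi$. The payoff of $G^\circ$ is $\frac12+4\gamma\varphi$, so that
\begin{equation} \label{eq: value}
\omega^*(G^\circ)=\tfrac12+4\gamma\sup\Phi.
\end{equation}

\subsection{Intermediate Results}

Lemma \ref{le: support} carries out S1, and Lemma \ref{le: honest} carries out S2.

\begin{lemma} \label{le: support}
For every free game with $k$ answers and every integer $q\geq1$,
\[
\E\sup_\Bscr\Big|\frac1N\sum_{i=1}^N\Gamma_\Bscr(x_i)-\E_x\Gamma_\Bscr(x)\Big|\leq2\sqrt{\frac kq}+\frac12\sqrt{\frac{2^{qk^2}}{N}}.
\]
\end{lemma}

\begin{lemma} \label{le: honest}
If $G$ is perfect, then some strategy for $G^\circ$ has $\Phi=1$.
\end{lemma}

The remaining lemmas concern an arbitrary projective strategy for $G^\circ$. The symbol $\kappa$ denotes a quantity of the form $(dk)^{O(1)}$, with an absolute exponent that may change between occurrences. It never depends on $\lambda$, on $G$, or on the strategy.

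A \emph{letter} is one of the self-adjoint contractions $\Pi_y$, $I-\Pi_y$ and $I-2\Pi_y$. A \emph{word} $W$ is a product of letters. Its \emph{mirror} $\tilde W$ is the product, in reverse order, of the corresponding letters formed from the $\tilde\Pi_y$. For linear combinations $X$ and $X'$ of words, we write $X\equiv X'$ if $X-X'$ is a sum of at most $\kappa$ terms $\theta\,W'\ell W$, where $\ell$ is a relation, $|\theta|\leq\kappa$, and $W,W'$ are words of length at most $\kappa$.

Such congruences may be multiplied on either side by words of length at most $\kappa$, and are preserved by taking adjoints. Polynomially many of them may be chained, since the numbers of terms add.

Lemma \ref{le: words} states that congruences hold approximately on $\psi$, and that $\ip{\cdot}$ is approximately a trace.

\begin{lemma} \label{le: words}
It holds that $\Delta\geq0$. Let $\delta=\sqrt\Delta$. For words $W,W'$ of length at most $\kappa$,
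\begin{equation} \label{eq: mirror}
\|W\psi-\tilde W\psi\|\leq\kappa\delta, \qquad |\ip{WW'}-\ip{W'W}|\leq\kappa\delta.
\end{equation}
If $X\equiv X'$, then $\|(X-X')E\psi\|\leq\kappa\delta$ for every projection $E$ of Alice, including $E=I$.
\end{lemma}

Given $(u,w)$, define exactly unitary words $U_s$ and exact projections $L_j,R_j$ by
\[
U_0=I, \qquad U_t=(I-2D_{t,\beta_t})U_{t'}, \qquad L_j=U_{-h}^*F_{-h,j}U_{-h}, \qquad R_j=U_h^*F_{h,j}U_h.
\]
Note that $L_j$ depends only on $u$, and $R_j$ only on $w$. Lemma \ref{le: path} states that $U_s$ transports position $0$ to position $s$.

\begin{lemma} \label{le: path}
It holds that $P_sP_{s'}\equiv0$ for $s\neq s'$, that $F_{s,j}F_{s,j'}\equiv0$ for $j\neq j'$, and that
\begin{equation} \label{eq: transport}
U_sP_0\equiv P_sU_s.
\end{equation}
If $(T_j)$ is any of the families $(L_j)$, $(R_j)$ or $(F_{0,j})$, then
\begin{equation} \label{eq: families}
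\sum_jT_j\equiv P_0, \qquad T_jT_{j'}\equiv0\ \ (j\neq j'), \qquad P_0T_j\equiv T_j\equiv T_jP_0.
\end{equation}
\end{lemma}

For a main question $x=(u,w,\rho,\alpha)$, define
\[
p_x=\sum_{\alpha'}V(u,w,\alpha,\alpha')\,\operatorname{Re}\ip{L_{\rho+\alpha}F_{0,\rho}R_{\rho+\alpha'}F_{0,\rho}}.
\]
Lemma \ref{le: reward} bounds the reward by $p_x$. Lemma \ref{le: extract} interprets $p_x$ as a winning probability in $G$.

\begin{lemma} \label{le: reward}
For every main question $x$, it holds that $m\,r_x\leq p_x+\kappa(\delta+\nu_x)$.
\end{lemma}

\begin{lemma} \label{le: extract}
It holds that $m\,\E_{(u,w)\sim\mu}\sum_{\rho,\alpha}p_x\leq\omega^*(G)+\kappa\delta$.
\end{lemma}

\subsection{Proof of Theorems \ref{th: sampling} and \ref{th: reduction}}

\begin{proof}[Proof of Theorem \ref{th: reduction}]
By \eqref{eq: Phi} and Lemmas \ref{le: reward} and \ref{le: extract}, there is a fixed $\kappa_0=(dk)^{O(1)}$ such that every projective strategy satisfies
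\[
\Phi\leq\omega^*(G)+(\kappa_0\delta-\lambda\delta^2)+\E\sum_{\rho,\alpha}(\kappa_0\nu_x-\lambda\nu_x^2)\leq\omega^*(G)+\frac{(k^2+1)\kappa_0^2}{4\lambda}.
\]
Choose $\lambda=(k^2+1)\kappa_0^2$, so that $\Phi\leq\omega^*(G)+\frac14$. Now $|\varphi|\leq(dk)^{O(1)}$. We may therefore fix $C_0$ so that $|4\gamma\varphi|\leq\frac12$, and the payoff lies in $[0,1]$. Part 2 follows from \eqref{eq: value}, and part 1 from \eqref{eq: value} and Lemma \ref{le: honest}. Part 3 holds by construction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th: sampling}]
Let $G'$ be obtained from $G$ by sampling only Alice's questions. By \eqref{eq: support}, Lemma \ref{le: support} bounds $\E|\omega^*(G')-\omega^*(G)|$. Condition on $G'$, which is again free, and apply the lemma to it with the players exchanged. Together these give
\[
\E\,|\omega^*(G_N)-\omega^*(G)|\leq4\sqrt{k/q}+\sqrt{2^{qk^2}/N}.
\]
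Taking $q=\lceil64k/\epsilon^2\rceil$ and $N\geq4\cdot2^{qk^2}/\epsilon^2$ proves \eqref{eq: upper}.

To prove \eqref{eq: lower}, let $d$ be the largest integer for which $\gamma=(2d)^{-C_0}\geq4\epsilon$. Consider games with two answers in which $u$ is uniform on $\{0,1\}^d$, the question $w$ has the form $(w_1,0,\ldots,0)$, and the players win if Alice's answer equals $w_1$. In the game $G_0$, the bit $w_1$ is uniform and independent of $u$. For a table $f:\{0,1\}^d\to\{0,1\}$, in the game $G_f$ it is $w_1=f(u)$.

The law of Alice's answer does not depend on Bob's question, so $\omega^*(G_0)=\frac12$. Each $G_f$ is perfect, since Alice can answer $f(u)$. Theorem \ref{th: reduction} gives
\[
\omega^*(G_0^\circ)\leq\tfrac12+3\gamma, \qquad \omega^*(G_f^\circ)\geq\tfrac12+4\gamma.
\]
These games have the same payoff function, and differ only in the law of Alice's question.

Let $f$ be uniformly random. The samples from $G_0^\circ$ and from $G_f^\circ$ can be coupled to agree unless two of the draws from $\mu$ share the same $u$. This has probability at most $N^22^{-d}$, so the expectations of $\hat\omega$ under the two laws differ by at most $N^22^{-d}$. If $\hat\omega$ has expected error at most $\epsilon$ on all of these games, then
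\[
N^22^{-d}\geq\gamma-2\epsilon\geq\gamma/2.
\]
For small $\epsilon$ this forces $N\geq2^{d/3}$. Since $d=\Omega(\epsilon^{-1/C_0})$, \eqref{eq: lower} follows with $c=1/(2C_0)$.
\end{proof}

\subsection{Proof of Lemmas \ref{le: support} -- \ref{le: extract}}

\begin{proof}[Proof of Lemma \ref{le: support}]
Independently of the $x_i$, draw questions $\bar y_1,\ldots,\bar y_q$ for Bob and uniform thresholds $\theta_1,\ldots,\theta_q\in[0,1]$. Let
\[
\hat H_a(x)=\frac1q\sum_{j=1}^q\sum_b1\{V(x,\bar y_j,a,b)>\theta_j\}\,B_{\bar y_j}^b.
\]
Define $\hat\Gamma_\Bscr(x)\in[0,1]$ in the same way as $\Gamma_\Bscr(x)$, with $\hat H_a$ in place of $H_a$.

The vector $\hat H_a(x)\psi$ is an average of $q$ independent vectors, each with norm at most $1$ and mean $H_a(x)\psi$. Hence $\E\|(\hat H_a(x)-H_a(x))\psi\|^2\leq1/q$, in any dimension. Every measurement satisfies $\sum_a\|A^a\psi\|^2\leq1$, so the Cauchy--Schwarz inequality gives
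\[
|\hat\Gamma_\Bscr(x)-\Gamma_\Bscr(x)|\leq\Big(\sum_a\|(\hat H_a(x)-H_a(x))\psi\|^2\Big)^{1/2}.
\]
Averaging over $(\bar y,\theta)$, we obtain for every $\Bscr$ and $x$ that
\begin{equation} \label{eq: maurey}
|\Gamma_\Bscr(x)-\E_{\bar y,\theta}\hat\Gamma_\Bscr(x)|\leq\sqrt{k/q}.
\end{equation}

For fixed $(\bar y,\theta)$, the function $\hat\Gamma_\Bscr$ depends on $x$ only through the pattern of $qk^2$ bits $1\{V(x,\bar y_j,a,b)>\theta_j\}$. This pattern does not involve $\Bscr$. The empirical and true means of $\hat\Gamma_\Bscr$ therefore differ, for all $\Bscr$ at once, by at most the total variation distance between the empirical and true laws of the pattern. If the true law is $\pi$, this distance has expectation at most
\[
\frac12\sum_v\sqrt{\pi_v/N}\leq\frac12\sqrt{2^{qk^2}/N}.
\]
Average over $(\bar y,\theta)$, and apply \eqref{eq: maurey} to both the empirical and the true mean.
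\end{proof}

\begin{proof}[Proof of Lemma \ref{le: honest}]
Let $\{A_u^\alpha\}$ and $\{B_w^{\alpha}\}$ be projective measurements on $\Kscr$ witnessing that $G$ is perfect. Let $\Sigma$ denote the shift $\ket j\mapsto\ket{j+1}$ on $\mathbb{C}^{\Z_k}$. Define unitaries on $\Kscr\otimes\mathbb{C}^{\Z_k}$ that add the answer to the second register:
\[
Y^-_u=\sum_\alpha A_u^\alpha\otimes\Sigma^\alpha, \qquad Y^+_w=\sum_\alpha B_w^\alpha\otimes\Sigma^\alpha.
\]
Let $\Mscr$ be the tensor product of $2^d$ copies of $\Kscr\otimes\mathbb{C}^{\Z_k}$, indexed by $z\in\mathbb{F}_2^d$. Let $X_i$ permute the copies according to $z\mapsto z+e_i$. Define step unitaries on $\Mscr$ by
\[
T_{t,\beta}=X_i^\beta\ \ \text{ if }|t|\in\{i,\,d+1+i\},\ 1\leq i\leq d, \qquad T_{\pm(d+1),\beta}=\bigotimes_zY^\pm_z.
\]
Given $(u,w)$, let $W_0=I$ and $W_t=T_{t,\beta_t}W_{t'}$. Each half of the path translates the copies, applies the whole table, and translates back. Consequently
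\begin{equation} \label{eq: table}
W_{-h}=\bigotimes_zY^-_{z+u}, \qquad W_h=\bigotimes_zY^+_{z+w}.
\end{equation}
On copy $0$ these act as $Y_u^-$ and $Y_w^+$.

Bob's space is $\mathbb{C}^m\otimes\Mscr$, where $\mathbb{C}^m$ is spanned by the positions. Let $P_s=\kb ss\otimes I$. Let $F_{s,j}$ project onto position $s$ and onto the value $j$ in the second register of copy $0$. Let $D_{t,\beta}=(Q-S)/2$, where
\[
S=\kb t{t'}\otimes T_{t,\beta}+\kb{t'}t\otimes T_{t,\beta}^*.
\]
On the range of $Q$, the operators $S$ and $Z$ are anticommuting self-adjoint involutions. Thus $D_{t,\beta}$ and all the forms in \eqref{eq: forms} are projections. Set $\Pi_f=f$, so that every relation vanishes.

The players share the maximally entangled state, and Alice uses the transposes $\tilde\Pi_y=\Pi_y^T$. Then $\tilde\Pi_y\psi=\Pi_y\psi$, and $\Delta=0$.

For $x=(u,w,\rho,\alpha)$ with $\mu(u,w)>0$, let $\Mscr_x\subset\Mscr$ be the range of $A_u^\alpha\otimes\kb\rho\rho$ acting on copy $0$. Let $E_x$ be the transpose of the projection onto the history states
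\[
\frac1{\sqrt m}\sum_s\ket s\otimes W_s\phi, \qquad \phi\in\Mscr_x.
\]
These states are annihilated by every $D_{t,\beta_t}$, and by $F_{0,j}$ for $j\neq\rho$. By \eqref{eq: table}, they are annihilated by $F_{-h,j}$ for $j\neq\rho+\alpha$. They are also annihilated by $F_{h,\rho+\alpha'}$ when $V(u,w,\alpha,\alpha')=0$, because then $B_w^{\alpha'}A_u^\alpha=0$. Hence $\nu_x=0$.

Each history state has weight $1/m$ at position $0$. Therefore
\[
r_x=\frac{\dim\Mscr_x}{m^2\dim\Mscr}=\frac{\operatorname{tr}A_u^\alpha}{m^2k\dim\Kscr}.
\]
Summing over $\rho$ and $\alpha$ gives $\sum m^2r_x=1$, so that $\Phi=1$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{le: words}]
Since $\ell$ and $\tilde\ell$ are commuting self-adjoint operators,
\[
2\ip{\tilde\ell\,\ell}=\|\ell\psi\|^2+\|\tilde\ell\psi\|^2-\|(\ell-\tilde\ell)\psi\|^2\geq\|\ell\psi\|^2-\Big(\sum_y\ell_y^2\Big)\sum_y\|(\Pi_y-\tilde\Pi_y)\psi\|^2.
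\]
By the choice of $\sigma$, it follows that
\[
\Delta\geq\sum_y\|(\Pi_y-\tilde\Pi_y)\psi\|^2+\sum_\ell\|\ell\psi\|^2.
\]
So $\|\ell\psi\|\leq\delta$ for each relation, and $\|(g-\tilde g)\psi\|\leq2\delta$ for each letter $g$. For a word $gW$,
\[
gW\psi-\tilde W\tilde g\psi=g(W-\tilde W)\psi+\tilde W(g-\tilde g)\psi.
\]
All letters are contractions, so induction gives $\|W\psi-\tilde W\psi\|\leq2\delta\cdot\operatorname{length}(W)$. The mirror of $W'^*$ is $\tilde W'^*$. Thus, with error at most $\kappa\delta$ at each approximate step,
\[
\ip{WW'}\approx\ip{\psi,W\tilde W'\psi}=\ip{\tilde W'^*\psi,W\psi}\approx\ip{W'^*\psi,W\psi}=\ip{W'W}.
\]
This proves \eqref{eq: mirror}. Finally,
\[
\|W'\ell W\psi\|\leq\|\ell\tilde W\psi\|+\kappa\delta=\|\tilde W\ell\psi\|+\kappa\delta\leq\kappa\delta.
\]
Hence $X\equiv X'$ implies $\|(X-X')\psi\|\leq\kappa\delta$. The same bound holds for $E\psi$, since $E$ is a contraction commuting with $X-X'$.
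\end{proof}

\begin{proof}[Proof of Lemma \ref{le: path}]
Each form $f$ in \eqref{eq: forms} is congruent to the projection $\Pi_f$, so that $f^2\equiv f$. We use the following fact:
\[
\text{if } g^2\equiv g,\ \ g'^2\equiv g'\ \text{ and }\ (g+g')^2\equiv g+g', \quad\text{then}\quad gg'\equiv g'g\equiv0.
\]
Indeed, the hypotheses give $gg'+g'g\equiv0$. Multiplying by $g$ on the left, and then on the right, gives $gg'\equiv-gg'g\equiv g'g$. Hence $2gg'\equiv0$.

The fact yields the orthogonality of the $P_s$, and that of the $F_{s,j}$ for each $s$. Fix $(t,\beta)$. Applying the fact to $D$ and $Q-D$ yields $QD\equiv DQ\equiv D$. It follows that
\[
QZ\equiv ZQ\equiv Z, \qquad QS\equiv SQ\equiv S, \qquad Z^2\equiv S^2\equiv Q^2\equiv Q.
\]
Let $Y=\frac35Z+\frac45S$. The last form in \eqref{eq: forms} is $(Q+Y)/2$, and its square is congruent to $(Q+2Y+Y^2)/4$. Hence $Y^2\equiv Q$. But also $Y^2\equiv Q+\frac{12}{25}(ZS+SZ)$, so that $SZ\equiv-ZS$. Since $I-2D=I-Q+S$,
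\[
(I-2D)P_{t'}\equiv\tfrac12S(Q+Z)\equiv\tfrac12(Q-Z)S\equiv P_t(I-2D).
\]
Applying this once for each step from $0$ to $s$ proves \eqref{eq: transport}.

For $s\in\{-h,0,h\}$, conjugate the congruences $\sum_jF_{s,j}\equiv P_s$ and $F_{s,j}F_{s,j'}\equiv0$ by the unitary $U_s$. With \eqref{eq: transport}, this gives the first two claims of \eqref{eq: families}. They imply the third.
\end{proof}

\begin{proof}[Proof of Lemma \ref{le: reward}]
In this proof, $\approx$ denotes equality of vectors or numbers up to an error $\kappa(\delta+\nu_x)$. Let $\xi=E_x\psi$, so that $r_x=\|P_0\xi\|^2$ and $\|\Pi_y\xi\|\leq\nu_x$ for $y\in\Nscr(x)$. Let
\[
L=L_{\rho+\alpha}, \qquad F=F_{0,\rho}, \qquad R=\sum_{\alpha'}V(u,w,\alpha,\alpha')R_{\rho+\alpha'}, \qquad M=LFR.
\]
By \eqref{eq: families}, we have $R^2\equiv R$ and $P_0M\equiv M\equiv MP_0$.

Each $D_{t,\beta_t}$ is forbidden, so $U_s\xi\approx\xi$ for all $s$. It follows that $L_j\xi\approx0$ whenever $F_{-h,j}$ is forbidden, and that $R_j\xi\approx0$ whenever $F_{h,j}$ is forbidden. By \eqref{eq: families}, we then have $L\xi\approx F\xi\approx R\xi\approx P_0\xi$. Therefore
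\[
M\xi\approx LFP_0\xi\approx LF\xi\approx LP_0\xi\approx L\xi\approx P_0\xi.
\]
By \eqref{eq: transport}, we also have $U_sP_0\xi\approx P_sU_s\xi\approx P_s\xi$. In particular, $\|P_s\xi\|^2\approx r_x$ for every $s$.

Define $\zeta_s=M^*U_s^*\psi$. The preceding estimates give
\begin{equation} \label{eq: cross}
\ip{\zeta_s,P_0\xi}=\ip{\psi,U_sMP_0\xi}\approx\ip{\psi,U_sP_0\xi}\approx\ip{\psi,P_s\xi}=\|P_s\xi\|^2\approx r_x,
\end{equation}
where the last equality holds because $E_x$ and $P_s$ are commuting projections.

Next, $\ip{\zeta_s,\zeta_{s'}}=\ip{U_sMM^*U_{s'}^*}$. For $s=s'$, the cyclicity in \eqref{eq: mirror} gives
\begin{equation} \label{eq: diagonal}
\|\zeta_s\|^2\approx\ip{MM^*}\approx\ip{LFRFL}\approx\ip{LFRF}, \qquad\text{so that}\quad \|\zeta_s\|^2\approx p_x.
\end{equation}
For $s\neq s'$, we have $U_sMM^*U_{s'}^*\equiv P_sU_sMM^*U_{s'}^*P_{s'}$ by \eqref{eq: transport}. Cyclicity and $P_{s'}P_s\equiv0$ then give
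\begin{equation} \label{eq: offdiagonal}
\ip{\zeta_s,\zeta_{s'}}\approx\ip{P_{s'}P_sU_sMM^*U_{s'}^*}\approx0.
\end{equation}
Combining \eqref{eq: cross}--\eqref{eq: offdiagonal} yields
\[
0\leq\Big\|\sum_s\zeta_s-mP_0\xi\Big\|^2\approx m\,p_x-2m^2r_x+m^2r_x.
\]
Dividing by $m$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma \ref{le: extract}]
In this proof, $\approx$ denotes an error of at most $\kappa\delta$. We first replace $(L_j)$ and $(R_j)$ by exact measurements. Order $\Z_k$ as $0,\ldots,k-1$, and let
\[
N_{s,0}=I, \qquad N_{s,j+1}=(I-F_{s,j})N_{s,j}, \qquad \hat F_{s,j}=N_{s,j}^*F_{s,j}N_{s,j}.
\]
Then $\hat F_{s,j}=N_{s,j}^*N_{s,j}-N_{s,j+1}^*N_{s,j+1}$. These operators are thus positive semidefinite, and their sum over $j$ is at most $I$. Lemma \ref{le: path} gives $\hat F_{s,j}\equiv F_{s,j}$. Define
\[
\hat L_j=U_{-h}^*\hat F_{-h,j}U_{-h}\equiv L_j, \qquad \hat R_j=U_h^*\hat F_{h,j}U_h\equiv R_j.
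\]
The word $\hat L_j$ is a palindrome, so its mirror $\Lambda_j$ is given by the same formula in Alice's projections. Hence the $\Lambda_j$ are also positive semidefinite, with sum at most $I$.

Fix $\rho$, write $F=F_{0,\rho}$, and consider the following strategy for $G$. The players share the normalization of $F\psi$. On question $u$, Alice answers $\alpha$ with the operator $\Lambda_{\rho+\alpha}$. On question $w$, Bob answers $\alpha'$ with the operator $\hat R_{\rho+\alpha'}$. The measurements are completed arbitrarily. Since payoffs are nonnegative,
\[
\E_{(u,w)\sim\mu}\sum_{\alpha,\alpha'}V(u,w,\alpha,\alpha')\ip{F\psi,\Lambda_{\rho+\alpha}\hat R_{\rho+\alpha'}F\psi}\leq\omega^*(G)\ip{F}.
\]
This also holds trivially if $F\psi=0$. By Lemma \ref{le: words},
\[
\ip{F\psi,\Lambda_j\hat R_{j'}F\psi}=\ip{F\hat R_{j'}F\Lambda_j}\approx\ip{F\hat R_{j'}F\hat L_j}\approx\ip{L_jFR_{j'}F}.
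\]
Summing over $\rho$ and using $\sum_\rho F_{0,\rho}\equiv P_0$ gives
\begin{equation} \label{eq: extracted}
\E_{(u,w)\sim\mu}\sum_{\rho,\alpha}p_x\leq\omega^*(G)\ip{P_0}+\kappa\delta.
\end{equation}

It remains to bound $\ip{P_0}$. By \eqref{eq: transport} and cyclicity, $\ip{P_s}\approx\ip{U_sP_0U_s^*}\approx\ip{P_0}$ for every $s$. By the orthogonality in Lemma \ref{le: path},
\[
0\leq\Big\|\Big(I-\sum_sP_s\Big)\psi\Big\|^2\approx1-m\ip{P_0}.
\]
Substituting $m\ip{P_0}\leq1+\kappa\delta$ into \eqref{eq: extracted} completes the proof.
\end{proof}

\appendix

\section{Proof of Theorem \ref{th: complexity}}

\subsection*{Preliminaries}

Given $k$ and $\epsilon$, let $N=2^{O(k^3/\epsilon^2)}$ be a sample size for which Theorem \ref{th: sampling} gives error at most $\epsilon/8$. Let $q=\lceil8/\epsilon\rceil$. A \emph{small game} is a free game with $N$ uniform questions per player, $k$ answers, and payoffs that are multiples of $1/q$. There are $(q+1)^{N^2k^2}$ small games.

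Sampling $G_z$ and rounding the payoffs gives a random small game $g$. Changing each payoff by at most $1/q$ changes the value by at most $1/q$. Hence
\begin{equation} \label{eq: small}
\E\,|\omega^*(g)-\omega^*(G_z)|\leq\epsilon/4.
\end{equation}

For part 3 we use the following form of $\mathsf{MIP}^*=\mathsf{RE}$.

\begin{theorem}[{\cite{fmz}, building on \cite{mipre, nz, dong}}] \label{th: fmz}
Each language $L\in\mathsf{RE}$ has a polynomial time verifier whose games $G_z$, which need not be free, have questions of $(\log n)^{O(1)}$ bits, $O(1)$ answers, and payoffs in $\{0,1\}$. If $z\notin L$, then $\omega^*(G_z)\leq\frac12$. If $z\in L$, then $G_z$ is won with certainty by a finite dimensional synchronous strategy.
\end{theorem}

A synchronous strategy of this kind can be taken to be projective on a maximally entangled state \cite{paulsen}. The games for $z\in L$ are therefore perfect in the sense of Section \ref{sec: main}.

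\subsection*{Proof of the theorem}

\begin{proof}[Proof of part 1]
When $k$ and $\epsilon$ are constant, there are finitely many small games. An algorithm can therefore contain a table of their values to within $\epsilon/16$. On input $z$, it samples $G_z$, estimates each sampled payoff by running the verifier repeatedly, rounds, and looks up the value. By \eqref{eq: small}, the average of a constant number of such trials is within $\epsilon/2$ of $\omega^*(G_z)$ with probability at least $2/3$. Comparison with $c_z+\epsilon/2$ then decides the language. Conversely, a verifier may ignore the players and run an amplified $\mathsf{BPP}$ algorithm.
\end{proof}

\begin{proof}[Proof of part 2]
Let $L$ be the set of strings whose Kolmogorov complexity is smaller than their length. This set is recursively enumerable, and by counting it omits some string of each length. Suppose that $L\in\AM^*[k,\epsilon]$.

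Fix $n$. By hypothesis $N$, $k$ and $q$ are $n^{o(1)}$, so there are $2^{n^{o(1)}}$ small games. Let $\mathcal{S}$ be the set of pairs $(g,j)$, with $g$ a small game and $0\leq j\leq q$, such that $\omega^*(g)>j/q$. This set can be enumerated by searching over finite dimensional strategies. Given its cardinality, we know when the enumeration is complete, and so we learn the value of every small game to within $1/q$.

For each $z\in\{0,1\}^n$, the law of $g$ can be computed by enumerating the verifier's coins. By \eqref{eq: small}, this determines $\omega^*(G_z)$ to within $3\epsilon/8$, which decides whether $z\in L$. Thus the first string of length $n$ outside $L$ can be computed from $n$, $N$, $k$, $q$, an $O(\log q)$-bit approximation of $\epsilon$, and $|\mathcal{S}|$. These occupy $n^{o(1)}$ bits, whereas the string has complexity at least $n$. This is a contradiction for large $n$.
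\end{proof}

\begin{proof}[Proof of part 3]
Apply Theorem \ref{th: reduction} to the games of Theorem \ref{th: fmz}. Here $d=(\log n)^{O(1)}$ and $k=O(1)$, so that $\gamma=(\log n)^{-O(1)}$. The resulting free games have two answers. Their value is at least $\frac12+4\gamma$ if $z\in L$, and at most $\frac12+3\gamma$ otherwise.

By part 3 of Theorem \ref{th: reduction}, the verifier runs in polynomial time. With fair coins it can approximate each question distribution separately, as well as the acceptance probabilities, so that the value changes by at most $\gamma/4$. The game remains free, and a gap of $\gamma/2$ remains.
\end{proof}

\begin{thebibliography}{99}
\bibitem{aim} S. Aaronson, R. Impagliazzo, and D. Moshkovitz. AM with multiple Merlins. In \emph{CCC}, 2014. arXiv:1401.6848.
\bibitem{afkk} N. Alon, W. Fernandez de la Vega, R. Kannan, and M. Karpinski. Random sampling and approximation of MAX-CSPs. \emph{J. Comput. System Sci.}, 67:212--243, 2003.
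\bibitem{bhhs} B. Barak, M. Hardt, T. Holenstein, and D. Steurer. Subsampling mathematical relaxations and average-case complexity. In \emph{SODA}, 2011. arXiv:0911.5526.
\bibitem{beiwu} X. Bei and W. Wu. The optimizer's windfall: bounding hindsight gain under random restrictions. arXiv:2611.03468, 2026.
\bibitem{bk} I. Bender and R. Krauthgamer. Optimal sample complexity for Max-Cut. arXiv:2611.03205, 2026.
\bibitem{bernasconi} M. Bernasconi, M. Castiglioni, A. Celli, G. Farina, and G. Malavolta. A subsampling theorem for constraint satisfaction problems with large arity. arXiv:2608.00203, 2026.
\bibitem{biau} G. Biau, L. Devroye, and G. Lugosi. On the performance of clustering in Hilbert spaces. \emph{IEEE Trans. Inform. Theory}, 54:781--790, 2008.
\bibitem{choi} D. Choi. Co-clustering of nonsmooth graphons. arXiv preprint, 2015.
\bibitem{dong} Y. Dong, H. Fu, A. Natarajan, M. Qin, H. Xu, and P. Yao. The computational advantage of MIP* vanishes in the presence of noise. In \emph{CCC}, 2024.
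\bibitem{fmz} H. Fu, K. Mastel, and X. Zhang. Succinct perfect zero-knowledge for MIP*. arXiv preprint, 2025.
\bibitem{mipre} Z. Ji, A. Natarajan, T. Vidick, J. Wright, and H. Yuen. MIP* = RE. arXiv:2001.04383, 2020.
\bibitem{ksv} A. Kitaev, A. Shen, and M. Vyalyi. \emph{Classical and Quantum Computation}. AMS, 2002.
\bibitem{mys} M. McKague, T. H. Yang, and V. Scarani. Robust self-testing of the singlet. \emph{J. Phys. A}, 45:455304, 2012.
\bibitem{nz} A. Natarajan and T. Zhang. Quantum free games. In \emph{STOC}, 2023.
\bibitem{neumann} B. H. Neumann and H. Neumann. Embedding theorems for groups. \emph{J. London Math. Soc.}, 34:465--479, 1959.
\bibitem{paulsen} V. Paulsen, S. Severini, D. Stahlke, I. Todorov, and A. Winter. Estimating quantum chromatic numbers. \emph{J. Funct. Anal.}, 270:2188--2222, 2016.
\bibitem{pisier} G. Pisier. Remarques sur un r\'esultat non publi\'e de B. Maurey. \emph{S\'eminaire d'Analyse Fonctionnelle}, 1980--81.
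\bibitem{potechin} A. Potechin. A note on amortized branching program complexity. In \emph{CCC}, 2017.
\end{thebibliography}

\end{document}
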